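\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Sharp matrix and operator corona estimates]{Sharp estimates in the matrix and operator corona theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an operator-valued analytic function on the disk with $D\le FF^*\le I$. For every $D$, we determine up to absolute constants the best bound for an analytic right inverse of $F$. For matrices with $r$ rows and $D=\delta^2I$, $\delta\le1/2$, it is $\sqrt r\,\delta^{-r-1}\log(1/\delta)$. This improves both the known upper bound and the known lower bound. The operator corona theorem holds exactly when $\det D>0$. In particular, in infinite dimension it fails for every $\delta<1$.
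\end{abstract}

\maketitle

\section{Introduction}

In this paper we find the true size of the constant in the matrix and operator corona theorems. Let $\E$ be a non-zero separable Hilbert space, and let $0\le D\le I$ be an operator on $\E$. We consider analytic functions $F$ on the unit disk $\D$, whose values are operators from some separable Hilbert space $\E_*$ to $\E$, such that
\begin{equation}\label{eq:data}
D\le F(z)F(z)^*\le I,\qquad z\in\D.
\end{equation}
Let $c(F)$ be the least value of $\|G\|_\infty$ among analytic $G$ with $FG=I$. It is infinite if there is no bounded solution. Let $C(D)$ be the supremum of $c(F)$ over all $F$ satisfying \eqref{eq:data}. When $\E=\C^r$ and $D=\delta^2I$, we write $C_r(\delta)$.

We begin with the history of the problem. Carleson \cite{Ca62} proved in 1962 that $c(F)<\infty$ for a finite row with $D=\delta^2>0$, and Fuhrmann \cite{Fu68} extended this to finite matrices in 1968. Around 1980, Rosenblum \cite{Ro80}, Tolokonnikov \cite{To81} and Uchiyama treated infinite rows, and Vasyunin showed that $C_r(\delta)<\infty$ for every $r$; see \cite{To81} and \cite[Appendix 3]{Ni86}. For small $\delta$, Uchiyama's estimate is $C_1(\delta)\lesssim\delta^{-2}\log(1/\delta)$, and Treil \cite{Tr02} later proved that $C_1(\delta)\gtrsim\delta^{-2}\log\log(1/\delta)$.

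Sz.-Nagy asked whether the theorem survives when $\dim\E=\infty$. Treil \cite{Tr89} showed that it does not, so that the dependence on $r$ cannot be removed. In 2002, Trent \cite{Tre02} obtained, for $\delta$ bounded away from $1$, the estimate
\begin{equation}\label{eq:trent}
C_r(\delta)\lesssim r\,\delta^{-r-1}\log(1/\delta).
\end{equation}
Treil and Wick \cite{TW05} then improved its numerical constant. In the other direction, Treil \cite{Tr04a} proved in 2004 that
\begin{equation}\label{eq:treil}
C_r(\delta)\ge(1-\delta)^r\delta^{-r},\qquad 0<\delta<1/3.
\end{equation}
Positive results in infinite dimension, under additional Hilbert--Schmidt or curvature hypotheses, were obtained in \cite{Tr04b,TW09}.

The bounds \eqref{eq:trent} and \eqref{eq:treil} differ by a factor that is exponential in $r$, and the second says nothing for $\delta$ near $1$. Two questions therefore remain.

\begin{question}\label{Q}
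What is the order of $C_r(\delta)$, as a function of both $r$ and $\delta$? For which $D$ does the operator corona theorem hold, and does it hold for $D=\delta^2I$ with $\delta$ close to $1$?
\end{question}

The proof of Lemma \ref{L:minors} below resembles an argument of Bellavita, Dellepiane and Luo \cite{BDL26}. To identify a Dirichlet space with a de Branges--Rovnyak space, they use Parseval's identity to write a potential as a sum of squares of countably many analytic functions. The countable corona theorem then turns two-sided bounds for this one scalar function into a lower bound for a co-analytic Toeplitz operator. In our setting the corresponding potential is $\det FF^*$, the sum of the squared moduli of the maximal minors. The first result says that this mechanism accounts for every case in which the operator corona theorem is true. We define $\det D$ as the product of the eigenvalues of $D$ if $I-D$ is of trace class, and as $0$ otherwise.

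\begin{theorem}\label{T:main1}
Every $F$ satisfying \eqref{eq:data} has a bounded analytic right inverse if and only if $\det D>0$. In particular, if $\dim\E=\infty$, the operator corona theorem fails for $D=\delta^2I$, for every $\delta<1$.
\end{theorem}

The main result completes the answer to Question \ref{Q}.

\begin{theorem}\label{T:main2}
Suppose that $\det D>0$, and set $K=\log(1/\det D)$ and $L=\log\|D^{-1}\|$. Then
\begin{equation}\label{eq:main}
\tfrac1{32}\,K(1+L)e^{K+L}\le C(D)^2-1\le7000\,K(1+L)e^{K+L}.
\end{equation}
In particular, uniformly in $r\ge1$ and $0<\delta<1$,
\[
C_r(\delta)^2-1\asymp r\,\delta^{-2r-2}\log\frac1\delta\,\log\frac e\delta .
\]
\end{theorem}

For $\delta\le1/2$ this reads
\[
C_r(\delta)\asymp\sqrt r\,\delta^{-r-1}\log(1/\delta).
\]
Thus neither \eqref{eq:trent} nor \eqref{eq:treil} is sharp. The case $r=1$ is included, but our subject is the dependence on the rank and on the operator $D$.

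Several ingredients come from earlier work. The use of minors goes back to Fuhrmann and Vasyunin. The sufficiency in Theorem \ref{T:main1} can also be derived from \cite{TW09}, so the new part of that theorem is the necessity. The upper bound in \eqref{eq:main} follows Wolff's method in the form given in \cite{Tre02,TW05,TW09}, and the gain of $\sqrt r$ comes from Lemma \ref{L:key}. This is a dimension-free embedding on the sublevel sets of $\det FF^*$, although matrix Carleson embeddings do depend on the dimension in general \cite{NPTV02}. The lower bound rests on Poletsky's theorem on analytic discs \cite{Po91}. Plurisubharmonic methods were used to prove the corona theorem itself by Berndtsson and Ransford \cite{BR86} and by Slodkowski \cite{Sl86}.

Section \ref{S:prelim} collects the tools. Theorem \ref{T:main1} is proved in Section \ref{S:one}, with an explicit counterexample. The two halves of Theorem \ref{T:main2} occupy Sections \ref{S:upper} and \ref{S:lower}, and Section \ref{S:further} gives some consequences.

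\section{Preliminaries}\label{S:prelim}

We denote by $m$ the normalized Lebesgue measure on the circle $\T$, by $|\cdot|$ the norm of a vector, and by $\|\cdot\|_2$ the norm in vector-valued $L^2(m)$. Inner products are linear in the first variable. The constants implied by $\lesssim$ and $\asymp$ are absolute.

\subsection{Toeplitz operators and corona theorems}
Let $T_F\colon H^2(\E_*)\to H^2(\E)$ be multiplication by $F$. Then $T_F^*h=P_+(F^*h)$, where $P_+$ is the Riesz projection. If $FG=I$, then $h=T_G^*T_F^*h$. Hence, as in \cite{BDL26}, the inequality
\begin{equation}\label{eq:toeplitz}
\|h\|_2\le A\,\|T_F^*h\|_2,\qquad h\in H^2(\E),
\end{equation}
holds with $A=\|G\|_\infty$. The \emph{Toeplitz corona theorem} \cite{SNF76,Ro80} is the converse: \eqref{eq:toeplitz} implies that $c(F)\le A$. The \emph{countable corona theorem} \cite{Ro80,To81} states that $C_1(\delta)<\infty$ for every $\delta>0$.

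The following reduction is standard.

\begin{lemma}\label{L:reduction}
Let $(u_j)$ be an orthonormal basis of $\E$, and let $P_r$ be the orthogonal projection of $\E$ onto $\operatorname{span}(u_1,\dots,u_r)\cong\C^r$. If $c(P_rF(\rho\,\cdot))\le A$ for all $r$ and all $0<\rho<1$, then $c(F)\le A$.
\end{lemma}

\begin{proof}
Let $r_n\to\dim\E$ and $\rho_n\to1$, and let $G_n$ be corresponding right inverses of norm at most $A$. By Montel's theorem, a subsequence of $G_nP_{r_n}$ converges pointwise, in the weak operator topology, to an analytic $G$ with $\|G\|_\infty\le A$. For large $n$, the number $\langle G_n(z)u_j,F(\rho_nz)^*u_i\rangle$ equals $\langle u_j,u_i\rangle$. In the limit we get $FG=I$.
\end{proof}

\subsection{Sums of squares and subharmonic functions}
We write $\Delta=\partial\db$ and $d\mu=\frac2\pi\log\frac1{|z|}\,dx\,dy$. Green's formula reads
\[
\int_\T U\,dm-U(0)=\int_\D\Delta U\,d\mu,\qquad U\in C^2(\overline\D).
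\]
It gives $\int_\D|h'|^2d\mu\le\|h\|_2^2$ for vector-valued polynomials $h$. If $U\ge0$ is continuous on $\overline\D$, subharmonic on $\D$ and smooth on an open set $O\subseteq\D$, the Poisson--Jensen formula gives
\begin{equation}\label{eq:jensen}
\int_O\Delta U\,d\mu\le\int_\T U\,dm.
\end{equation}

Fixing an orthonormal basis of $\E_*$, we view an operator $F\colon\E_*\to\C^r$ as a matrix with rows $F_1,\dots,F_r$. Let $W(F)$ be the sequence of its $r\times r$ minors. Parseval's identity for $F_1\wedge\dots\wedge F_r$ is the Cauchy--Binet formula
\begin{equation}\label{eq:parseval}
\det FF^*=|W(F)|^2 .
\end{equation}

For a smooth positive definite matrix function $M$, set
\[
\Gamma_M=\Delta M-(\partial M)M^{-1}\db M=\db\big((\partial M)M^{-1}\big)M .
\]
Direct differentiation shows that, for every smooth scalar function $q>0$,
\begin{equation}\label{eq:gamma}
\Delta\log\det M=\tr(M^{-1}\Gamma_M),\qquad \Gamma_{qM}=q\,(\Gamma_M+M\Delta\log q).
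\end{equation}

\begin{lemma}\label{L:gram}
Let $F$ be an analytic function with $r$ rows on an open set, and suppose that $M=FF^*$ is invertible, with eigenvalues $\lambda_1\ge\dots\ge\lambda_r$.
\begin{enumerate}
\item[(i)] The function $\log(\lambda_1\cdots\lambda_k)$ is subharmonic for $1\le k\le r$.
\item[(ii)] We have $\Gamma_M=F'\Pi F'^*$, where $\Pi=I-F^*M^{-1}F$ is the orthogonal projection onto $\ker F$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product $\lambda_1\cdots\lambda_k$ is the maximum of $\det(JMJ^*)=|W(JF)|^2$ over the coisometries $J\colon\C^r\to\C^k$. The logarithm of the norm of an analytic vector is subharmonic, and so is a continuous supremum of subharmonic functions. This proves (i). For (ii), substitute $\partial M=F'F^*$, $\db M=FF'^*$ and $\Delta M=F'F'^*$.
\end{proof}

\subsection{Disc envelopes}
An \emph{analytic disc} in an open set $X\subseteq\C^n$ is a map $f\colon\overline\D\to X$ that is analytic near $\overline\D$. Poletsky's theorem \cite{Po91,BS92} states that, if $\phi$ is upper semicontinuous on $X$, then its envelope
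\begin{equation}\label{eq:envelope}
\Phi(p)=\inf\Big\{\int_\T\phi\circ f\,dm:\ f\text{ an analytic disc in }X,\ f(0)=p\Big\}
\end{equation}
is either plurisubharmonic or identically $-\infty$ on each component of $X$. Constant discs show that $\Phi\le\phi$.

\section{Proof of Theorem \ref{T:main1}}\label{S:one}

We use one lemma for each implication. The first applies the countable corona theorem to the potential \eqref{eq:parseval}.

\begin{lemma}\label{L:minors}
Let $F$ have $r$ rows, with $\|F\|_\infty\le1$ and $\det FF^*\ge\kappa^2>0$ on $\D$. Then $c(F)\le C_1(\kappa)$.
\end{lemma}

\begin{proof}
By \eqref{eq:parseval} we have $\kappa\le|W(F)|\le1$. Hence there is $H\in H^\infty(\ell^2)$ with $H\cdot W(F)=1$ and $\|H\|_\infty\le C_1(\kappa)$, where the dot is the bilinear pairing. For a row $v$ and a column $k\in\C^r$, put
\[
w(v,k)=W(F+kv)-W(F)=\sum_{j=1}^rk_j\,W(F_1,\dots,F_{j-1},v,F_{j+1},\dots,F_r).
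\]
We claim that $|w(v,k)|\le|v|\,|k|$. Multiplying $F$ and $k$ on the left by a unitary matrix does not change $|w(v,k)|$, so we may assume that $k=|k|e_1$. The claim is then Hadamard's inequality.

The formula $vGk=H\cdot w(v,k)$ therefore defines an analytic $G$ with $\|G\|_\infty\le\|H\|_\infty$. Taking $v=F_i(z)$ and $k=e_j$ shows that $FG=I$.
\end{proof}

The second lemma is the counterexample. It uses the familiar device of very lacunary powers. It is also close in spirit to the weighted shift examples for resolvent tests, such as the one in \cite{JZ09}.

\begin{lemma}\label{L:example}
Let $0<\delta_j<1$ satisfy $\sum_{j\ge1}(1-\delta_j^2)=\infty$. There is an analytic $F$ with $\diag(\delta_j^2)\le FF^*\le I$ on $\D$ and $c(F)=\infty$.
\end{lemma}

\begin{proof}
Put $d_j=\sqrt{\delta_j}$, $b_j=(1-d_j^2)^{1/2}$ and $p_r=d_1\cdots d_r$. Then $p_r\to0$. Let $(e_j)_{j\ge0}$ be the standard basis of $\ell^2$. Given integers $0=n_0<n_1<n_2<\cdots$, define rows by $\nu_0=e_0$ and
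\begin{equation}\label{eq:example}
F_j=d_je_j+b_jz^{n_j}\nu_{j-1},\qquad \nu_j=-b_jz^{-n_j}e_j+d_j\nu_{j-1},\qquad j\ge1.
\end{equation}
Then $z^{n_j}\nu_j$ and $F_j$ are polynomials, and $F_j(0)=d_je_j$. On $\T$, the pair $(F_j,\nu_j)$ is obtained from $(e_j,\nu_{j-1})$ by a unitary matrix. Hence, on $\T$, the rows $F_1,\dots,F_r,\nu_r$ form an orthonormal basis of the span of $e_0,\dots,e_r$. By the maximum principle, the matrix $F^{(r)}$ with rows $F_1,\dots,F_r$ is a contraction on $\overline\D$.

We choose the exponents so that, for every $r$,
\begin{equation}\label{eq:strict}
F^{(r)}F^{(r)*}-\diag(\delta_1^2,\dots,\delta_r^2)\quad\text{is positive definite on }\overline\D.
\end{equation}
Since $|F_j|\ge d_j>\delta_j$, this is clear for $r=1$. Suppose that it holds for $r$. For $i\le r$,
\[
\langle F_{r+1},F_i\rangle=b_{r+1}z^{n_{r+1}-n_r}\langle z^{n_r}\nu_r,F_i\rangle .
\]
The last inner product is continuous on $\overline\D$ and vanishes on $\T$. So the new off-diagonal entries tend to $0$ uniformly as $n_{r+1}\to\infty$. By compactness, \eqref{eq:strict} holds for $r+1$ when $n_{r+1}$ is large. The matrix $F$ with rows $F_j$, $j\ge1$, is thus analytic and satisfies the required inequalities.

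We now test \eqref{eq:toeplitz}. The column $h_r=F^{(r)}e_0/z$, extended by zeros, is a polynomial. The coordinate of $\nu_r$ along $e_0$ is $p_r$. By orthonormality, on $\T$ we have
\[
|h_r|^2=1-p_r^2,\qquad F^*h_r=\bar z\,F^{(r)*}F^{(r)}e_0=\bar z\,(e_0-p_r\nu_r^*).
\]
Since $P_+(\bar ze_0)=0$, we get $\|T_F^*h_r\|_2\le p_r\to0$, while $\|h_r\|_2\to1$. Hence $c(F)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main1}]
Suppose that $\det D>0$, and take an orthonormal basis of eigenvectors of $D$. If $F$ satisfies \eqref{eq:data}, then $\det(P_rFF^*P_r^*)\ge\det D$ for every $r$. Lemmas \ref{L:minors} and \ref{L:reduction} give $c(F)\le C_1(\sqrt{\det D})$.

Suppose that $\det D=0$. If $D$ is not invertible, the constant $F=D^{1/2}$ has no right inverse. Otherwise $I-D$ is not of trace class. In this case there are an orthonormal sequence $(u_j)$ and numbers $\delta_j$ as in Lemma \ref{L:example} such that
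\[
I-D\ge\sum_j(1-\delta_j^2)\,u_ju_j^* .
\]
Indeed, if $I-D$ is compact we use its eigenvectors. If it is not, we use a basis of an infinite-dimensional spectral subspace on which $I-D$ is bounded below. Take the function of Lemma \ref{L:example}, with the closed span of the $u_j$ as target space. Its direct sum with the identity of the orthogonal complement satisfies \eqref{eq:data} and has no bounded analytic right inverse.
\end{proof}

\section{Proof of Theorem \ref{T:main2}: the upper bound}\label{S:upper}

Until the final proof of this section, we use the following normalization. The function $F$ has $r$ rows and is analytic near $\overline\D$, and $M=FF^*$ satisfies
\begin{equation}\label{eq:normal}
I\le M\le e^LI,\qquad \psi:=\log\det M\le K\qquad\text{on }\overline\D,
\end{equation}
where $K>0$. Note that $\psi\ge0$. Let $\Pi$ be the orthogonal projection onto $\ker F$. We fix a non-zero $\C^r$-valued polynomial $h$ in $z$, and an $\E_*$-valued polynomial $g$ in $\bar z$ with $g(0)=0$. We set
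\[
\xi=\Pi g,\qquad X=M^{-1/2}\big(h'-(\partial M)M^{-1}h\big),\qquad Y=\Pi F'^*M^{-1}h .
\]
The first lemma is a weighted version of computations in \cite{TW05,TW09}.

\begin{lemma}\label{L:wolff}
We have
\begin{equation}\label{eq:form}
\Big|\int_\T\langle F^*M^{-1}h,g\rangle\,dm\Big|\le\int_\D\big(|X|\,|\partial\xi|+|Y|\,|\db\xi|\big)\,d\mu.
\end{equation}
Moreover,
\begin{align}
\int_\D e^{\psi}|\partial\xi|^2d\mu&\le eKe^K\|\xi\|_2^2,\label{eq:xi1}\\
\int_\D e^{\psi/2}|\db\xi|^2d\mu&\le9(1+eK)e^K\|\xi\|_2^2,\label{eq:xi2}\\
\int_\D|Y|^2d\mu&\le eK\|h\|_2^2.\label{eq:Y}
\end{align}
\end{lemma}

\begin{proof}
Differentiation gives $\db(F^*M^{-1})=\Pi F'^*M^{-1}$, and hence $\partial\Pi=-F^*M^{-1}F'\Pi$. Thus $\partial\xi=-F^*M^{-1}F'\xi$ is orthogonal to $\ker F$. On the other hand, $F\xi=0$ gives $\db\xi\in\ker F$. By \eqref{eq:gamma} and Lemma \ref{L:gram}, $\Delta\psi$ is the squared Hilbert--Schmidt norm of $M^{-1/2}F'\Pi$. Therefore
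\begin{equation}\label{eq:curv}
|\partial\xi|^2=|M^{-1/2}F'\xi|^2\le|\xi|^2\Delta\psi,\qquad |Y|^2\le|h|^2\Delta\psi .
\end{equation}
We have $\db\langle F^*M^{-1}h,g\rangle=\langle F'^*M^{-1}h,\xi\rangle$ and $\partial(M^{-1}h)=M^{-1/2}X$. It follows that
\[
\Delta\langle F^*M^{-1}h,g\rangle=\langle X,M^{-1/2}F'\xi\rangle+\langle Y,\db\xi\rangle ,
\]
and Green's formula gives \eqref{eq:form}.

Applying $\partial$ to $\langle\xi,\partial\xi\rangle=0$ gives $\langle\xi,\Delta\xi\rangle=-|\partial\xi|^2$. Hence $\partial|\xi|^2=\langle\xi,\db\xi\rangle$ and $\Delta|\xi|^2=|\db\xi|^2-|\partial\xi|^2$. With $Z_t=\db\xi+t(\db\psi)\xi$, we obtain
\[
\Delta\big(e^{t\psi}|\xi|^2\big)=e^{t\psi}\big(t|\xi|^2\Delta\psi-|\partial\xi|^2+|Z_t|^2\big).
\]
For $t>0$, the integral of this function against $\mu$ is at most $e^{tK}\|\xi\|_2^2$. In view of \eqref{eq:curv}, the choice $t=1+1/K$ gives \eqref{eq:xi1}. The choices $t=1$ and $t=1/2$, together with \eqref{eq:curv} and \eqref{eq:xi1}, give
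\[
\int_\D e^{\psi}|Z_1|^2d\mu\le e^K\|\xi\|_2^2,\qquad \int_\D e^{\psi/2}|Z_{1/2}|^2d\mu\le(1+eK)e^K\|\xi\|_2^2 .
\]
Since $\db\xi=2Z_{1/2}-Z_1$, \eqref{eq:xi2} follows. Finally, $\Delta(e^{\psi/K}|h|^2)\ge K^{-1}|h|^2\Delta\psi$, which with \eqref{eq:curv} gives \eqref{eq:Y}.
\end{proof}

The weights in \eqref{eq:xi1} and \eqref{eq:xi2} show that $X$ and $Y$ matter mainly where the determinant is small. There they admit a bound that involves neither $r$ nor $K$.

\begin{lemma}\label{L:key}
For every $s>0$,
\[
\int_{\{\psi<s\}}\big(|X|^2+|Y|^2\big)\,d\mu\le52\,(1+s)(1+L)\,\|h\|_2^2 .
\]
\end{lemma}

\begin{proof}
Off the finitely many zeros of $h$, let
\[
P=\frac{hh^*}{|h|^2},\qquad N=M+P,\qquad \kappa=1+\frac{\langle M^{-1}h,h\rangle}{|h|^2}\in[1,2].
\]
Since $P$ is a rank-one projection and $M\ge I$,
\begin{equation}\label{eq:rankone}
N\le2M,\qquad N^{-1}h=\kappa^{-1}M^{-1}h,\qquad\det N=\kappa\det M .
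\end{equation}
The reason for this choice is that $|h|^2N$ is again a Gram matrix of analytic rows:
\begin{equation}\label{eq:tilde}
|h|^2N=\widetilde F\widetilde F^*,\qquad \widetilde F=(h_1F,\dots,h_rF,\,h)\colon\E_*^r\oplus\C\to\C^r .
\end{equation}

\textit{Step 1: a subharmonic function.} Let $\lambda_1\ge\dots\ge\lambda_r\ge1$ be the eigenvalues of $N$, and let $x_j=\log\lambda_j\in[0,1+L]$. Put $R=1+s$, and define
\[
\Psi=\max\Big\{\sum_j\big(\rho_jx_j-\tfrac12\rho_j^2\big):\ \rho_1\ge\dots\ge\rho_r\ge0,\ \sum_j\rho_j\le R\Big\}
\]
and $S=\Psi+R\log|h|^2$. The function $\Psi$ is continuous where $h\ne0$, and
\begin{equation}\label{eq:Psi}
0\le\Psi\le R(1+L).
\end{equation}
With $\rho_{r+1}=0$, the function $\sum_j\rho_jx_j+R\log|h|^2$ equals
\[
\sum_{k=1}^r(\rho_k-\rho_{k+1})\log\big(|h|^{2k}\lambda_1\cdots\lambda_k\big)+\Big(R-\sum_j\rho_j\Big)\log|h|^2 .
\]
It is subharmonic by \eqref{eq:tilde} and Lemma \ref{L:gram}(i). Hence $S$ is subharmonic where $h\ne0$.

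\textit{Step 2: its Laplacian on the sublevel set.} Let $O=\{z\in\D:\psi<s,\ h\ne0\}$. On $O$ we have $\sum_jx_j=\psi+\log\kappa<R$. So the maximum is attained at $\rho_j=x_j$, and
\[
\Psi=\tr f(N),\qquad f(t)=\tfrac12\log^2t.
\]
In particular, $\Psi$ is smooth on $O$. Fix a point of $O$, and let $(b_{ij})$ be the matrix of $\partial N$ in an orthonormal eigenbasis of $N$ at that point. The formula for the derivative of a matrix function gives
\[
\Delta\Psi=\tr\big(f'(N)\Delta N\big)+\sum_{i,j}\frac{f'(\lambda_i)-f'(\lambda_j)}{\lambda_i-\lambda_j}\,|b_{ij}|^2,
\]
where difference quotients at equal points are derivatives. We substitute $\Delta N=\Gamma_N+(\partial N)N^{-1}(\partial N)^*$ and use $tf'(t)=\log t$. This yields
\begin{equation}\label{eq:hessian}
\Delta\Psi=\tr\big(N^{-1}(\log N)\Gamma_N\big)+\sum_{i,j}\frac{\log\lambda_i-\log\lambda_j}{\lambda_j(\lambda_i-\lambda_j)}\,|b_{ij}|^2 .
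\end{equation}
The difference quotient of the logarithm is at least $1/\max(\lambda_i,\lambda_j)\ge1/(\lambda_i\lambda_j)$. Hence the last sum is at least the squared Hilbert--Schmidt norm of $N^{-1/2}(\partial N)N^{-1}$.

We turn to the trace. The projection onto $\ker\widetilde F$ dominates $\Pi\oplus\dots\oplus\Pi\oplus0$, and $(h_iF)'\Pi=h_iF'\Pi$. By Lemma \ref{L:gram}(ii), $\Gamma_{|h|^2N}\ge|h|^2\Gamma_M$. By \eqref{eq:gamma}, this means that
\[
\Gamma_N\ge\Gamma_M-N\Delta\log|h|^2 .
\]
Moreover, since $\log t\ge1-1/t$ and $N-I\ge P$,
\[
N^{-1}\log N\ge N^{-1}(N-I)N^{-1}\ge N^{-1}PN^{-1}.
\]
Recall that $\Gamma_M\ge0$ and $\tr\log N<R$. The trace in \eqref{eq:hessian} is therefore at least
\[
\tr(N^{-1}PN^{-1}\Gamma_M)-R\,\Delta\log|h|^2 .
\]
Using \eqref{eq:rankone}, we conclude that on $O$
\begin{align*}
|h|^2\Delta S&\ge|N^{-1/2}(\partial N)N^{-1}h|^2+\langle\Gamma_MN^{-1}h,N^{-1}h\rangle\\
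&\ge\tfrac18|M^{-1/2}(\partial N)M^{-1}h|^2+\tfrac14|Y|^2 .
\end{align*}
The operator $\partial P=(I-P)h'h^*/|h|^2$ has norm at most $|h'|/|h|$. As $\partial M=\partial N-\partial P$, we get $|X|\le2|h'|+|M^{-1/2}(\partial N)M^{-1}h|$. Thus
\begin{equation}\label{eq:pointwise}
|X|^2+|Y|^2\le8|h'|^2+16|h|^2\Delta S\qquad\text{on }O.
\end{equation}

\textit{Step 3: integration.} Following Uchiyama, we exponentiate. Let
\[
U=|h|^2\exp\frac{\Psi}{R(1+L)},\qquad\text{so that}\qquad \log U=\frac{S}{R(1+L)}+\frac L{1+L}\log|h|^2 .
\]
By \eqref{eq:Psi}, $|h|^2\le U\le e|h|^2$. Extended by $0$ at the zeros of $h$, the function $U$ is continuous on $\overline\D$ and subharmonic on $\D$. On $O$,
\[
\Delta U\ge U\Delta\log U\ge\frac{|h|^2\Delta S}{R(1+L)} .
\]
By \eqref{eq:jensen}, $\int_O|h|^2\Delta S\,d\mu\le eR(1+L)\|h\|_2^2$. The lemma follows from \eqref{eq:pointwise}, because $8+16e<52$.
\end{proof}

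\begin{proof}[Proof of the upper bound in Theorem \ref{T:main2}]
Assume \eqref{eq:normal} first. Integrating Lemma \ref{L:key} against $\frac12e^{-s/2}ds$ on $(0,\infty)$ gives
\[
\int_\D e^{-\psi/2}\big(|X|^2+|Y|^2\big)\,d\mu\le156(1+L)\|h\|_2^2 .
\]
Apply the Cauchy--Schwarz inequality, with weights $e^{\mp\psi/2}$, to both terms of \eqref{eq:form}. For $Y$ we use the better of this estimate and \eqref{eq:Y}, and we note that
\[
(1+eK)\min\{eK,\,156(1+L)\}\le157\,eK(1+L).
\]
By \eqref{eq:xi1} and \eqref{eq:xi2},
\[
\Big|\int_\T\langle F^*M^{-1}h,g\rangle\,dm\Big|\le\Lambda\,\|h\|_2\|\Pi g\|_2,\qquad \Lambda^2=16\cdot157\,eK(1+L)e^K .
\]
By the Riesz representation theorem there is $v\in L^2(\E_*)$, with $v=\Pi v$ and $\|v\|_2\le\Lambda\|h\|_2$, such that $u=F^*M^{-1}h-v$ is orthogonal to every $g$. Then $u\in H^2(\E_*)$ and $Fu=h$. The two terms of $u$ are orthogonal, so $\|u\|_2^2\le(1+\Lambda^2)\|h\|_2^2$. Since $\|h\|_2^2=\langle u,T_F^*h\rangle$ and polynomials are dense, \eqref{eq:toeplitz} holds with $A^2=1+\Lambda^2$. Hence $c(F)^2\le1+\Lambda^2$.

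Now let $F$ satisfy \eqref{eq:data}. If $K=0$, then $FF^*=I$, so $F$ is constant and $c(F)=1$. If $K>0$, take an eigenbasis of $D$ and put $D_r=P_rDP_r^*$. The functions $D_r^{-1/2}P_rF(\rho\,\cdot)$ satisfy \eqref{eq:normal}. Multiplying their right inverses on the right by $D_r^{-1/2}$ and applying Lemma \ref{L:reduction}, we get
\[
c(F)^2\le e^L(1+\Lambda^2)\le e^L+6900\,K(1+L)e^{K+L}.
\]
It remains to observe that $e^L-1\le Le^L\le Ke^{K+L}$.
\end{proof}

\section{Proof of Theorem \ref{T:main2}: the lower bound}\label{S:lower}

Fix numbers $L=L_1\ge\dots\ge L_r>0$, and let $K=L_1+\dots+L_r$. Let $\Omega$ be the open set of $r\times(r+1)$ matrices $F$ such that
\[
\diag(e^{-L_1},\dots,e^{-L_r})<FF^*<I ,
\]
meaning that both differences are positive definite.

\begin{proposition}\label{P:lower}
If $c(F)\le A<\infty$ for every analytic disc $F$ in $\Omega$, then
\[
A^2-1\ge\tfrac1{32}K(1+L)e^{K+L}.
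\]
\end{proposition}

We first encode the hypothesis in a plurisubharmonic function. For $F\in\Omega$ and an arbitrary $r\times(r+1)$ matrix $V$, let
\[
\phi(F,V)=\max\{\re\tr(VG):\ FG=I,\ \|G\|\le A\},
\]
where $G$ ranges over $(r+1)\times r$ matrices. The hypothesis for constant discs shows that the set is not empty. By compactness, $\phi$ is upper semicontinuous. Let $\Phi$ be its envelope \eqref{eq:envelope}.

If $(F,V)$ is an analytic disc and $G$ is an analytic right inverse of $F$ of norm at most $A$, then
\[
\int_\T\phi(F,V)\,dm\ge\re\int_\T\tr(VG)\,dm=\re\tr\big(V(0)G(0)\big).
\]
Hence $\Phi$ is finite and $\Phi(F,0)=0$. By Poletsky's theorem, $\Phi$ is plurisubharmonic. For a unitary matrix $U$, a number $t>0$ and an $r\times r$ matrix $T$, we have
\begin{equation}\label{eq:symmetry}
\Phi(FU,VU)=\Phi(F,V),\qquad\Phi(F,tV+TF)=t\,\Phi(F,V)+\re\tr T .
\end{equation}
Indeed, $\phi$ satisfies these identities, and the linear maps involved permute the analytic discs.

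Let $Q=\prod_j(-L_j,0)$. For $x\in Q$, write $d_j=e^{x_j/2}$ and $p=d_1\cdots d_r$. For a column $w\in\C^r$, define
\[
B(x,w)=\Phi\big((\diag d,\,0),\ (0,\,w/p)\big).
\]
Here each matrix is split into its first $r$ columns and its last column.

\begin{lemma}\label{L:bellman}
The function $B$ has the following properties.
\begin{enumerate}
\item[(i)] It is positively homogeneous in $w$, and $0\le B(x,w)\le\sqrt{A^2-1}\,|w|/p$.
\item[(ii)] It is convex in $x$.
\item[(iii)] Let $1\le j\le r$, $\eta>0$, $s\in\R$ and $a\in\R^r$. If the four points $x\pm2a$ and $x\pm2a+\eta e_j$ lie in $Q$, then
\begin{multline*}
B(x,w)+\gamma\Big(s+\big(a_j+\textstyle\sum_ia_i\big)\re w_j\Big)\\
\le\int_\T B\big(x+\eta e_j+2a\re z,\ w-sze_j\big)\,dm(z),
\end{multline*}
where
\[
\gamma=\gamma_j(x,\eta)=e^{-\eta}\sqrt{e^\eta-1}\,\exp\Big(-\tfrac12\big(x_j+\textstyle\sum_ix_i\big)\Big).
\]
In particular, $B$ is non-decreasing in each $x_j$.
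\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $F\in\Omega$ has mutually orthogonal rows. We claim that
\begin{equation}\label{eq:normalform}
\Phi(F,V)=\re\sum_i\frac{\langle V_i,F_i\rangle}{|F_i|^2}+B(x,w),
\end{equation}
where $x_i=\log|F_i|^2$, and $w_i$ is the determinant of $F$ with the row $V_i$ appended at the bottom. Choose a unitary $U$ with $FU=(\diag d,0)$. Adjusting its last column, we may assume that $\det U=1$. Then $VU=TFU+(0,w/p)$, where $T_{ii}=\langle V_i,F_i\rangle/|F_i|^2$. The claim follows from \eqref{eq:symmetry}.

(i) By \eqref{eq:symmetry}, $B(x,\zeta w)=|\zeta|B(x,w)$ for $\zeta\in\C$. This function of $\zeta$ is subharmonic, so $B\ge0$. A right inverse $G$ of $(\diag d,0)$ consists of $(\diag d)^{-1}$ and a last row $y$, so that $G^*G\ge I+y^*y$. If $\|G\|\le A$, then $|y|^2\le A^2-1$. The upper bound now follows from $\Phi\le\phi$.

(ii) For $a\in\R^r$, put $\sigma=\sum_ia_i$. By \eqref{eq:normalform},
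\[
\Phi\big((\diag(d_ie^{a_iz}),\,0),\ (0,\,e^{-\sigma z}w/p)\big)=B(x+2a\re z,\,w).
\]
This is a subharmonic function of $z$ that depends only on $\re z$. Hence it is convex in $\re z$.

(iii) Let $b=d_j\sqrt{e^\eta-1}$, and consider
\[
F(z)=\diag(e^{a_iz})\,\big(\diag d,\ bze_j\big),\qquad V(z)=\big(0,\ e^{-\sigma z}(w-sze_j)/p\big).
\]
The rows of $F(z)$ are orthogonal, and the logarithms of their squared norms form the vector
\[
x+2a\re z+\log\big(1+(e^\eta-1)|z|^2\big)e_j .
\]
It lies in the convex set $Q$ for $|z|\le1$, so $F$ is an analytic disc in $\Omega$. The vector of determinants in \eqref{eq:normalform} is $w-sze_j$. Only the term $i=j$ of the sum in \eqref{eq:normalform} can be non-zero, and on $\T$ it equals
\[
\gamma\,\bar z\,(w_j-sz)\,e^{-(\sigma+a_j)z}.
\]
Its mean is $-\gamma\,(s+(\sigma+a_j)w_j)$. The sub-mean value inequality for $\Phi(F(z),V(z))$ is now the assertion. Monotonicity is the case $a=0$, $s=0$.
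\end{proof}

\begin{proof}[Proof of Proposition \ref{P:lower}]
We move along the diagonal of $Q$. Set
\[
\ell=(L_1,\dots,L_r),\qquad x(t)=-(1-t)\ell,\qquad0<t<1 .
\]
Notice that $p\to1$ as $t\to1$.

\textit{Case 1: $L\le1$.} Define
\[
n(x)=\sup_{w\in\C^r}\big(2B(x,w)-|w|^2\big)=\sup_{|w|=1}B(x,w)^2 .
\]
This function is convex, and $0\le n\le(A^2-1)/p^2$. Lemma \ref{L:bellman}(iii) with $a=0$ and $s=\gamma$ gives
\[
2B(x,w)+2\gamma^2\le n(x+\eta e_j)+|w|^2+\gamma^2 .
\]
Taking the supremum over $w$, we get $n(x)+\gamma_j(x,\eta)^2\le n(x+\eta e_j)$.

Apply this for $j=1,\dots,r$ in turn, with $\eta=\varepsilon L_j$, and let $\varepsilon\to0$. We find that the right derivative of the convex function $t\mapsto n(x(t))$ is at least
\[
\sum_jL_je^{(1-t)(K+L_j)}\ge Ke^{(1-t)K}.
\]
By convexity, $A^2-1\ge(1-t)Ke^{(1-t)K}$ for every $t$. Letting $t\to0$, we obtain
\[
A^2-1\ge Ke^K\ge\frac1{2e}K(1+L)e^{K+L}.
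\]

\textit{Case 2: $L\ge1$.} The function $v(t)=B(x(t),e_1)$ is non-negative, convex and non-decreasing. Fix $\alpha\in\R$. For small $\varepsilon>0$, apply Lemma \ref{L:bellman}(iii) with
\[
j=1,\qquad w=e_1,\qquad s=0,\qquad\eta=\varepsilon^2L,\qquad a=\alpha\varepsilon\ell .
\]
By monotonicity in $x_2,\dots,x_r$, we get
\[
v(t)+\alpha\varepsilon(K+L)\,\gamma_1(x(t),\varepsilon^2L)\le\int_\T v\big(t+\varepsilon^2+2\alpha\varepsilon\re z\big)\,dm(z).
\]
At almost every $t$, the monotone function $v'$ is differentiable and $v$ has a second order Taylor expansion. At such a point, comparing the terms of order $\varepsilon^2$ gives
\[
\alpha(K+L)\sqrt L\,e^{(1-t)(K+L)/2}\le v'(t)+\alpha^2v''(t).
\]
Since $\alpha$ is arbitrary, $4v'(t)v''(t)\ge(K+L)^2Le^{(1-t)(K+L)}$. The increments of the non-decreasing function $(v')^2$ dominate the integral of its derivative. Therefore
\[
v'(t)^2\ge\tfrac12(K+L)L\,e^{K+L}\big(1-e^{-t(K+L)}\big).
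\]
As $K+L\ge2$, the right-hand side is at least $\frac14KLe^{K+L}$ for $t\ge1/2$. Integrating $v'$ over $(1/2,1)$ and using Lemma \ref{L:bellman}(i), we conclude that
\[
A^2-1\ge\lim_{t\to1}v(t)^2\ge\tfrac1{16}KLe^{K+L}\ge\tfrac1{32}K(1+L)e^{K+L}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{T:main2}]
We may assume that $D\ne I$. List the eigenvalues of $D$ smaller than $1$, with multiplicity, as $e^{-L_j}$, where $L=L_1\ge L_2\ge\cdots$. Identify the span of the first $r$ corresponding eigenvectors with $\C^r$. If $F$ is an analytic disc in $\Omega$, then $F\oplus I$ satisfies \eqref{eq:data}, so $c(F)\le c(F\oplus I)\le C(D)$. Proposition \ref{P:lower} gives the lower bound in \eqref{eq:main} with $L_1+\dots+L_r$ in place of $K$. We take the supremum over $r$.

The statement about $C_r(\delta)$ is the case $L=\log\delta^{-2}$, $K=rL$.
\end{proof}

\section{Further results}\label{S:further}

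We record two consequences of the main theorems. The first describes the behaviour for large rank.

\begin{corollary}
For fixed $0<\delta<1$, the ratio $C_r(\delta)/(\sqrt r\,\delta^{-r})$ stays between two positive constants that depend only on $\delta$. For a sequence $(\delta_r)$ in $(0,1)$, the constants $C_r(\delta_r)$ are bounded if and only if $\inf_r\delta_r^{\,r}>0$.
\end{corollary}

\begin{proof}
Both statements follow from \eqref{eq:main} with $K=rL$. For the second, note that $L\le K$, so that $K(1+L)e^{K+L}$ is bounded exactly when $K$ is.
\end{proof}

The second concerns de Branges--Rovnyak spaces. For $\|F\|_\infty\le1$, let $\mathcal H(F)$ be the space of $\E$-valued functions with reproducing kernel
\[
k^F(z,w)=\frac{I-F(z)F(w)^*}{1-z\bar w},
\]
and let $\iota_F$ be its inclusion in $H^2(\E)$.

\begin{corollary}
The estimate $(1-|z|^2)k^F(z,z)\le I-D$, $z\in\D$, forces $\|\iota_F\|<1$ if and only if $\det D>0$. In that case the infimum of $1-\|\iota_F\|^2$ over all such $F$ is comparable to $\big(1+K(1+L)e^{K+L}\big)^{-1}$.
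\end{corollary}

\begin{proof}
The estimate is a restatement of \eqref{eq:data}. Since $\iota_F\iota_F^*=I-T_FT_F^*$, the Toeplitz corona theorem gives $1-\|\iota_F\|^2=c(F)^{-2}$. Now apply Theorems \ref{T:main1} and \ref{T:main2}.
\end{proof}

\begin{remark}
Proposition \ref{P:lower} uses only $r\times(r+1)$ matrices, so a one-dimensional kernel already produces the worst order of growth. The function \eqref{eq:example} with $\delta_j=\delta$ also has a one-dimensional kernel at every point of $\D$, since it is surjective everywhere and $\ker F(0)=\C e_0$. Thus the codimension one conjecture, disproved in \cite{Tr04a} for $\delta<1/3$, fails for every $\delta<1$.
\end{remark}

\begin{remark}
The constants $1/32$ and $7000$ have not been optimized, and we do not determine the exact value of $C(D)$.
\end{remark}

\end{document}
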